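# Exponential mixing for the nonlinear wave equation with localised damping and four localised Brownian motions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cubic wave equation in a bounded domain of $\mathbb R^3$ when the damping and the random force act only in part of the domain, for instance in an arbitrarily thin layer along the boundary. The force is white in time, and four Brownian motions suffice. We prove that the process has a unique stationary measure in the energy space and converges to it exponentially fast. The damping satisfies the usual multiplier condition, and the support of the noise satisfies the geometric control condition. The sizes of the damping, the noise and the deterministic force are arbitrary, and the potential may have two wells. Irreducibility follows from a vibrational mechanism: high-frequency waves emitted from the support of the noise make the averaged potential convex throughout the domain.

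## 1. Introduction

Let $D\subset\mathbb R^3$ be a bounded connected domain with smooth boundary. We consider the equation
$$
\partial_t^2u+a(x)\partial_tu-\Delta u+f(u)=h(x)+\sum_{j=1}^m\varphi_j(x)\dot\beta_j(t),\qquad u|_{\partial D}=0,\tag{1.1}
$$
in the phase space $\mathcal H=H^1_0(D)\times L^2(D)$. Here the $\beta_j$ are independent standard Brownian motions and $h\in L^2(D)$. The function $f$ is a real cubic polynomial with positive leading coefficient, such as the Klein–Gordon nonlinearity $u^3-\lambda u$. The damping $a\ge0$ is smooth and satisfies condition (D) of Section 2, for which it is enough that $a>0$ on $\partial D$.

The simplest noise that we can treat is built from one function $\chi\in C^\infty(\bar D)$ vanishing on $\partial D$:
$$
m=4,\qquad(\varphi_1,\dots,\varphi_4)=(\chi,\ x_1\chi,\ x_2\chi,\ x_3\chi).\tag{1.2}
$$

**Main Theorem.** *Suppose that the set $\{\chi\ne0\}$ satisfies the geometric control condition. Then the process $X_t=(u(t),\partial_tu(t))$ defined by (1.1), (1.2) has a unique stationary measure $\mu$ on $\mathcal H$. There are $C,\kappa>0$ such that*
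$$
\Big|\mathbb E\,\psi(X_t)-\int_{\mathcal H}\psi\,d\mu\Big|\le C(1+|X_0|_{\mathcal H})\,e^{-\kappa t},\qquad t\ge0,
$$
*for any non-random $X_0\in\mathcal H$ and any 1-Lipschitz function $\psi:\mathcal H\to[-1,1]$.*

Thus both $a$ and $\chi$ may vanish outside a boundary layer, in which case the equation is deterministic and conservative in the bulk. The general statement is Theorem 2.1. It also applies when the noise acts on the first $N$ eigenfunctions of the Laplacian, with $N$ depending only on $D$.

We first recall earlier work. For constant damping, Barbu and Da Prato [BD] proved uniqueness of the stationary measure under a smallness condition on $f$. Martirosyan [M, Chapter 3] removed that condition and obtained exponential mixing for subcubic nonlinearities. This result is the basis of the large deviation theorems in Chapters 4 and 5 of [M]. It requires the noise to act on a number of eigenfunctions that depends on the damping, on $f$, on $h$ and on the size of the noise.

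For the Navier–Stokes system, Hairer and Mattingly [HM] showed that a fixed number of modes is enough, and Shirikyan [S] treated bounded noise localised in space. Localised white noise was recently treated for two parabolic equations by Liu, Xiang and Zhang [LXZ1, LXZ2]. For the Schrödinger equation with bounded degenerate noise, see [CXZ].

Two papers on the wave equation are closest to ours. Liu, Wei, Xiang, Zhang and Zhao [LWXZZ] proved exponential mixing for $f(u)=u^3$, $h=0$, with localised damping and a localised *bounded* noise. There both regions satisfy the multiplier condition, and the number of excited modes depends on the size of the noise. Liu and Lu [LL] obtained a spectral gap for the three-dimensional damped cubic equation with degenerate white noise. We know of no mixing result for the wave equation with white noise in which the damping and the noise are confined to part of the domain.

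The proof has to overcome three difficulties.

1. *Low regularity.* Solutions only have finite energy, which is too little for the usual semimartingale computation of Hörmander brackets. We measure distances in $L^2\times H^{-1}$, so that adjoint solutions have finite energy, and we use covariations with the driving noise, in the spirit of [FT]. This shows that an unobservable adjoint solution vanishes on the support of the noise.
2. *Unique continuation.* The potential $f'(u)$ is rough in time, so the geometric control condition does not directly give unique continuation. It does give a Fredholm property. Since $u$ is analytic in the noise, unique continuation then holds almost surely.
3. *Irreducibility.* The unforced equation may have several stable states. The known global controllability argument [JL] uses time reversal, which is lost when the damping acts outside the control region. We instead emit Gaussian waves of very high frequency. In the limit they add a large mass term everywhere in $D$, and the resulting equation has a single equilibrium.

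The third argument is an analogue of Kapitza's pendulum. It uses the $L^p$ bounds for random waves familiar from [BL], and the mass term is the one that appears in triviality results such as [HRW]. We have not seen it used for controllability.

The other tools are known. We use saturation [AS, GHM], the splitting of the linearised flow into a contraction and a compact operator (cf. [CXZ]), approximate right inverses [KNS], weighted Hölder distances [BKS], and the weak Harris theorem [HMS].

The result is restricted to cubic polynomials. We also do not know whether the geometric control condition on the noise can be dropped.

Section 2 contains the general theorem and the scheme of its proof. A priori estimates are derived in Section 3, non-degeneracy in Section 4, and irreducibility in Section 5. The proof is completed in Section 6, and the examples are checked in the Appendix.

### Notation

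We write $\|\cdot\|_p$ for the norm of $L^p(D)$, and $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and scalar product of $L^2(D)$. Let $\mathcal H_-=L^2\times H^{-1}$. For $y=(u,v)$, put
$$
|y|^2=\|\nabla u\|^2+\|v\|^2,\qquad|y|_-^2=\|u\|^2+\|v\|_{H^{-1}}^2.
$$
The ball $B_R=\{y\in\mathcal H:|y|\le R\}$ is compact for $|\cdot|_-$, and this norm induces on it the weak topology of $\mathcal H$.

The space $\Omega_T$ consists of continuous paths $[0,T]\to\mathbb R^m$ vanishing at $0$. It carries the Wiener measure, whose Cameron–Martin space is denoted by $\mathsf H_T$. The transition function of (1.1) is $P_t(y,\cdot)$, and $|\cdot|_L^*$ is the dual-Lipschitz distance between measures on $\mathcal H$. The letters $c,C$ denote positive constants that may change from line to line.

## 2. Main result and scheme of its proof

### 2.1. Hypotheses and statement

After rescaling $u$ and changing $h$, we may assume that $f(u)=u^3+c_2u^2+c_1u$. Let $n$ be the outer normal to $\partial D$.

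**(D)** The function $a\in C^\infty(\bar D)$ is non-negative. There is $x_0\in\mathbb R^3\setminus\bar D$ such that $a>0$ on the closure of $\Gamma=\{x\in\partial D:(x-x_0)\cdot n>0\}$.

The profiles $\varphi_j$ belong to $C^\infty(\bar D)$ and vanish on $\partial D$. Let $\mathcal A$ be the linear span of all products of an odd number of profiles, with repetitions allowed. We assume that there is an open set $\omega\subset D$ with the following two properties.

**(N1)** The closure of $\mathcal A$ in $L^2(D)$ contains $L^2(\omega)$.

**(N2)** There is $T_0>0$ such that the solutions of $\ddot p-a\dot p-\Delta p=0$ with data in $\mathcal H_-$ satisfy
$$
|(p,\dot p)(0)|_-^2\le C\int_0^{T_0}\!\!\int_\omega p^2\,dx\,dt .
$$

By [BLR], (N2) follows from the geometric control condition, that is, from the requirement that every generalised ray of some fixed length meets $\omega$. As usual, this condition is understood to exclude contacts of infinite order between $\partial D$ and its tangent lines. For any smooth $D$, (N2) holds when $\omega$ contains a boundary layer [Zh], and in particular when $\omega=D$.

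**Theorem 2.1.***Under (D), (N1) and (N2), equation (1.1) has a unique stationary measure $\mu$, and there are $C,\kappa>0$ such that*
$$
|P_t(y,\cdot)-\mu|_L^*\le C(1+|y|)e^{-\kappa t},\qquad y\in\mathcal H,\ t\ge0.\tag{2.1}
$$

The next lemma, proved in the Appendix, shows that Theorem 2.1 contains the Main Theorem. Let $e_1>0,e_2,\dots$ be an orthonormal basis of Dirichlet eigenfunctions, with eigenvalues $\lambda_j$.

**Lemma 2.2.** *(a) The profiles (1.2) satisfy (N1) with $\omega=\{\chi\neq0\}$.*

*(b) There is $N=N(D)$ such that (N1) holds with $\omega=D$ whenever the span of the profiles contains $e_1,\dots,e_N$.*

### 2.2. Scheme of the proof

Call $d:\mathcal H^2\to[0,1]$ *distance-like* if it is symmetric, lower semicontinuous and vanishes exactly on the diagonal. Let $W_d(\nu,\nu')$ be the infimum of $\mathbb E\,d(X,X')$ over all couplings of $\nu$ and $\nu'$. We use the following form of [HMS, Theorem 4.8].

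**Theorem 2.3 (weak Harris theorem).** *Let $V\ge0$ be continuous and satisfy $\mathbb E V(X_t)\le e^{-ct}V(X_0)+K_V$. Suppose that there are $t_*>0$, $\epsilon>0$ and a distance-like function $d$ such that*
$$
W_d\big(P_{t_*}(y,\cdot),P_{t_*}(y',\cdot)\big)\le\tfrac12d(y,y')\quad\text{if }d(y,y')<1,\tag{2.2}
$$
$$
W_d\big(P_{t_*}(y,\cdot),P_{t_*}(y',\cdot)\big)\le1-\epsilon\quad\text{if }V(y),V(y')\le4K_V.\tag{2.3}
$$
*Put $\tilde d(y,y')=[d(y,y')(1+V(y)+V(y'))]^{1/2}$. Then there is $\bar t>0$ such that $W_{\tilde d}(P_{\bar t}^*\nu,P_{\bar t}^*\nu')\le\frac12W_{\tilde d}(\nu,\nu')$ for all probability measures $\nu,\nu'$.*

The function $V$ is constructed in Proposition 3.2. We shall take $d$ to be a weighted small power of $|y-y'|_-$. Inequality (2.2) will follow from Proposition 4.1, which says that the noise can almost surely move the solution in a dense set of directions. Inequality (2.3) will follow from Proposition 5.1. Finally, Strichartz estimates convert convergence in $\mathcal H_-$ into convergence in $\mathcal H$.

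## 3. A priori estimates

### 3.1. Pathwise solutions

Let $A(u,v)=(v,\Delta u-av)$. We quote three facts on linear equations.

- **(L1)** The operator $A$ generates a $C_0$-group on $\mathcal H$. Under (D), $\|e^{tA}\|\le Ce^{-\alpha t}$ for $t\ge0$ and some $\alpha>0$ [BLR, Zu]. The same holds on $\mathcal H_-$, because $A:\mathcal H\to\mathcal H_-$ is an isomorphism.
- **(L2)** Solutions of $\ddot w-\Delta w=0$ with data $y\in\mathcal H$ satisfy $\|w\|_{L^5(0,1;L^{10})}\le C|y|$ [BLP].
- **(L3)** Let (D) hold and $q\in L^\infty(\mathbb R;L^3)$. If $(w,\dot w)\in C(\mathbb R;\mathcal H_-)$, $\ddot w-\Delta w+qw=0$ and $aw=0$, then $w=0$. This follows from the internal observability inequality in [DZZ, Theorem 2.2].

Let $\beta\in\Omega_T$ and $\xi=\sum\varphi_j\beta_j$. The function $X-(0,\xi)$ solves the equation without noise, with the additional force $(\xi,-a\xi)\in C([0,T];\mathcal H)$. The nonlinearity is a continuous polynomial map of $\mathcal H$. The energy estimate therefore gives a unique global solution $X_t=S_t(y,\beta)$. It is bounded on bounded sets of $(y,\beta)$ and depends real-analytically on $(y,\beta)$.

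By (L2) and the Duhamel formula,
$$
\|u\|_{L^5(t,t+1;L^{10})}\le C\Big(|X_t|+\int_t^{t+1}(1+|X_s|^3)\,ds+\sup_{s\in[t,t+1]}|\beta(s)-\beta(t)|\Big).\tag{3.1}
$$
We shall also use the interpolation inequality
$$
\|w\|_6\le\|w\|^{1/6}\|w\|_{10}^{5/6}.\tag{3.2}
$$
Together with the Arzelà–Ascoli theorem, it gives the following fact on any bounded time interval.

**(C)** A set that is bounded in $L^\infty_tH^1_0\cap W^{1,\infty}_tL^2\cap L^5_tL^{10}$ is relatively compact in $L^3_tL^6$.

**Lemma 3.1.** *If $y_k\rightharpoonup y$ in $\mathcal H$ and $\beta_k\to\beta$ in $\Omega_T$, then $u_k\to u$ in $L^3(0,T;L^6)$, and*
$$
S_T(y_k,\beta_k)-S_T(y,\beta)-e^{TA}(y_k-y)\to0\quad\text{in }\mathcal H.
$$

*Proof.* By (3.1) and (C), the sequence $u_k$ is relatively compact in $L^3L^6$. Each limit point solves the equation with data $(y,\beta)$, so it equals $u$. Hence $f(u_k)\to f(u)$ in $L^1L^2$, and the Duhamel formula gives the second claim. ∎

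For $q\in L^1(0,T;L^3)$ and $g\in\mathsf H_T$, consider
$$
\ddot w+a\dot w-\Delta w+qw=\sum_j\varphi_j\dot g_j,\qquad(w,\dot w)(0)=z\in\mathcal H_-,\tag{3.3}
$$
and write $(w,\dot w)(T)=J_qz+K_qg$.

Multiplication by an element of $L^3$ maps $H^1_0$ to $L^2$ and $L^2$ to $H^{-1}$, with norm bounded by a multiple of the $L^3$ norm. Both maps are compact, as one sees by approximating with bounded functions. Consequently, the operators $J_q:\mathcal H_-\to\mathcal H_-$ and $K_q:\mathsf H_T\to\mathcal H_-$ depend continuously on $q$ in operator norm, and $J_q-e^{TA}$ is compact.

If $u$ and $u'$ are the solutions with data $(y,\beta)$ and $(y',\beta+g)$, then
$$
S_T(y',\beta+g)-S_T(y,\beta)=J_q(y'-y)+K_qg,\qquad q=\int_0^1f'(u+s(u'-u))\,ds.\tag{3.4}
$$

### 3.2. A Lyapunov function

**Proposition 3.2.** *There are a continuous function $V:\mathcal H\to[1,\infty)$ and constants $c,\eta_0>0$ such that $c(1+|y|^2)\le V(y)\le C(1+|y|^4)$ and, for $X_0=y$ and $0<\eta\le\eta_0$,*
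$$
\mathbb EV(X_t)\le e^{-ct}V(y)+C,\tag{3.5}
$$
$$
\mathbb E\exp\big(\eta V(X_t)\big)\le C\exp\big(\eta e^{-ct}V(y)\big),\qquad
\mathbb E\exp\Big(c\eta\int_0^tV(X_s)ds\Big)\le e^{\eta V(y)+Ct}.\tag{3.6}
$$
*Inequality (3.5) also holds for the solution with $\beta=0$.*

*Proof.* *Step 1: The multiplier.* Let $F(u)=\int_0^uf$, and define
$$
E(y)=\int_D\big(\tfrac12v^2+\tfrac12|\nabla u|^2+F(u)-hu\big)dx+C_0.
$$
For large $C_0$, the function $E$ is comparable to $1+|y|^2+\|u\|_4^4$.

Choose $\zeta\in C^\infty(\bar D;[0,1])$ vanishing near $\bar\Gamma$, such that $1-\zeta$ has compact support in $\{a>0\}\subset\bar D$. The field $Z=\zeta(x)(x-x_0)$ satisfies $Z\cdot n\le0$ on $\partial D$. Choose a smooth $\vartheta\ge1$ that equals $1$ outside a compact subset of $\{a>0\}$ and is a large constant on $\operatorname{supp}(1-\zeta)$. Put
$$
M(y)=\int_Dv\,(Z\cdot\nabla u+\vartheta u)\,dx.
$$
For $\beta=0$, integration by parts gives
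$$
\begin{aligned}
\dot M={}&\int_D\Big[(\vartheta-\tfrac12\operatorname{div}Z)(v^2-|\nabla u|^2)-(DZ\,\nabla u)\cdot\nabla u+F(u)\operatorname{div}Z-\vartheta uf(u)\Big]dx\\
&+\int_D\Big[\tfrac12u^2\Delta\vartheta+(h-av)(Z\cdot\nabla u+\vartheta u)\Big]dx+\tfrac12\int_{\partial D}(Z\cdot n)|\partial_nu|^2 .
\end{aligned}
$$
Outside $\operatorname{supp}(1-\zeta)$ we have $DZ=I$. It follows that, everywhere in $D$, the first integrand is at most
$$
(Ca-\tfrac12)v^2-\tfrac12|\nabla u|^2-\tfrac14u^4+C(1+|u|^3).
$$
The boundary term is non-positive, and the other terms are absorbed by Young's inequality. Thus
$$
\dot M\le-cE+C\int_Dav^2dx+C,\qquad\dot E=-\int_Dav^2dx.
$$
These computations are valid for solutions with data in the domain of $A$, which remain in it. The integrated inequalities extend to $\mathcal H$ by continuity.

*Step 2: Moments.* Let $V=E+\varepsilon M$ with $\varepsilon$ small. Since $M$ is linear in $v$, the Itô formula gives
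$$
dV\le(-c_0V+C)\,dt+d\mathcal N,\qquad d\langle\mathcal N\rangle\le CV\,dt,
$$
where $\mathcal N$ is a local martingale. This proves (3.5). For small $\eta$, the second inequality in (3.6) follows because $\exp(\eta\mathcal N-\frac12\eta^2\langle\mathcal N\rangle)$ is a supermartingale. The same argument, applied to $\eta e^{-c_0(t-s)/2}V(X_s)$ for $0\le s\le t$, gives the first. ∎

### 3.3. The unforced equation

**Lemma 3.3.** *Let $b\in L^\infty(D)$ and $h_1\in L^2(D)$, and consider*
$$
\ddot u+a\dot u-\Delta u+f(u)+bu=h_1.
$$
*The equilibria of this equation form a compact subset of $\mathcal H$, and their first components belong to $H^2$. For any $R,\delta>0$ there is $t_0$ such that every trajectory issued from $B_R$ comes within $\mathcal H$-distance $\delta$ of an equilibrium before time $t_0$.*

*Proof.* Equilibria are bounded in $H^1_0$ by coercivity, and hence in $H^2$.

Suppose that the second claim fails. The energy is coercive and non-increasing. After shifting time, we therefore find uniformly bounded trajectories $X^k$ on $[-k,k]$ that stay at distance at least $\delta$ from the equilibria and satisfy
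$$
\int_{-k}^k\int_Da\dot u_k^2\,dx\,dt\to0.
$$
By (3.1) and (C), a subsequence of $u_k$ converges in $L^3_{\rm loc}L^6$ to a bounded solution $u$ on $\mathbb R$ with $a\dot u=0$. Applying (L3) to $w=\dot u$, we see that $e=(u,0)$ is an equilibrium. For fixed $s>0$, the Duhamel formula gives
$$
X^k_0-e=e^{sA}(X^k_{-s}-e)+o(1)\quad\text{in }\mathcal H.
$$
By (L1), this is a contradiction when $s$ is large. ∎

## 4. Non-degeneracy of the linearised equation

**Proposition 4.1.** *There is $C_*$ with the following property. If $y\in B_R$ and $T\ge C_*\ln(2+R)$, then for almost every $\beta\in\Omega_T$ the operator $K_{f'(u)}$ has dense range in $\mathcal H_-$. Here $u$ is the solution with data $(y,\beta)$.*

Consider the adjoint equation
$$
\ddot p-a\dot p-\Delta p+f'(u)p=0,\qquad(p,\dot p)(0)=z\in\mathcal H,\tag{4.1}
$$
and write $(p,\dot p)(t)=\Psi_tz$. The operators $\Psi_t$ are invertible on $\mathcal H$ and adapted to the filtration of $\beta$. The Duhamel formula shows that $\Psi_t$ and $\Psi_t^*$ are strongly continuous in $t$.

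If $w$ solves (3.3) with $q=f'(u)$, then
$$
\frac d{dt}\big[\langle\dot w,p\rangle-(w,\dot p)+(aw,p)\big]=\sum_j(p,\varphi_j)\dot g_j.\tag{4.2}
$$
The expression in brackets is a duality between $\mathcal H_-$ and $\mathcal H$. It therefore suffices to prove that, almost surely, the only $z$ satisfying
$$
(p(t),\varphi_j)=0\qquad\text{for }0\le t\le T,\ 1\le j\le m\tag{4.3}
$$
is $z=0$. This is the content of Lemmas 4.3 and 4.4.

### 4.1. From the profiles to the set $\omega$

**Lemma 4.2.** *Let $\ell:\mathcal H\to\mathcal H^*$ be a continuous polynomial map. Almost surely, the following holds for all $z\in\mathcal H$: if $\langle\ell(X_t),\Psi_tz\rangle=0$ on $[0,T]$, then*
$$
\big\langle D\ell(X_t)(0,\varphi_j),\Psi_tz\big\rangle=0\qquad\text{for }0\le t\le T,\ 1\le j\le m.
$$

*Proof.* The process $G_t=\Psi_t^*\ell(X_t)$ is continuous and adapted. Let $\delta=2^{-n}T$ and $t_k=k\delta$, and let $\Delta_k$ denote the increment over $[t_k,t_{k+1}]$.

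Let $\bar X_k$ and $\bar\Psi_k$ be the values at time $t_{k+1}$ obtained from $X_{t_k}$ and $\Psi_{t_k}$ by switching off the noise at time $t_k$. Put $\bar G_k=\bar\Psi_k^*\ell(\bar X_k)$. This vector is determined by the noise up to time $t_k$.

Almost surely, $\beta$ is Hölder continuous with exponent $2/5$. The Gronwall inequality gives, uniformly in $k$,
$$
X_{t_{k+1}}-\bar X_k=(0,\Delta_k\xi)+O(\delta^{7/5}),\qquad\|\Psi_{t_{k+1}}-\bar\Psi_k\|=O(\delta^{7/5}).
$$
With $C_i(t)=\Psi_t^*D\ell(X_t)(0,\varphi_i)$, we obtain
$$
\Delta_kG=(\bar G_k-G_{t_k})+\sum_iC_i(t_{k+1})\Delta_k\beta_i+O(\delta^{4/5}).\tag{4.4}
$$
In particular, $\max_k|\bar G_k-G_{t_k}|\to0$ almost surely.

Multiply (4.4) by $\Delta_k\beta_j$ and sum over $t_k<t$, where $t/T$ is dyadic. The three terms on the right behave as follows.

- The first gives a martingale transform whose quadratic variation tends to zero. It therefore tends to zero in probability.
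- The second converges to $\int_0^tC_j(s)ds$, because the $C_i$ are continuous and the quadratic covariation of $\beta_i$ and $\beta_j$ is $\delta_{ij}t$.
- The third contributes $O(\delta^{1/5})$.

Along a subsequence, we thus have almost surely, for all such $t$ and all $j$,
$$
\sum_{t_k<t}\Delta_kG\,\Delta_k\beta_j\longrightarrow\int_0^tC_j(s)\,ds\quad\text{in }\mathcal H^*.
$$
The exceptional set does not depend on $z$. If all the $G_t$ annihilate $z$, then so do these integrals, and hence so do the $C_j(t)$. ∎

**Lemma 4.3.** *Almost surely, (4.3) implies that $p=0$ on $[0,T]\times\omega$.*

*Proof.* Let $\psi$ be a product of profiles such that $(p(t),\psi)\equiv0$. Differentiating twice in time, we get
$$
(\dot p,a\psi)+(p,\Delta\psi)-(f'(u)p,\psi)=0.
$$
Since $(u,v)$ and $(p,\dot p)$ are continuous in $\mathcal H$, we may differentiate once more:
$$
(a\dot p-f'(u)p,a\psi)-(\nabla p,\nabla(a\psi))+(\dot p,\Delta\psi)-(f'(u)\dot p,\psi)-(f''(u)vp,\psi)=0.
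$$
This identity has the form required in Lemma 4.2, and only its last term involves $v$. Hence
$$
(f''(u)p,\varphi_i\psi)\equiv0.
$$
Differentiating this identity gives $(f''(u)\dot p,\varphi_i\psi)+6(vp,\varphi_i\psi)=0$. A second application of Lemma 4.2 yields
$$
(p,\varphi_i\varphi_j\psi)\equiv0.
$$
There are countably many products. By induction, $p(t)$ is orthogonal to $\mathcal A$, and (N1) completes the proof. ∎

### 4.2. Almost sure unique continuation

**Lemma 4.4.** *There is $C_*$ such that, for $y\in B_R$ and $T\ge C_*\ln(2+R)$, the operator*
$$
O(\beta):\mathcal H\to L^2((0,T)\times\omega)^2,\qquad z\mapsto(p,\dot p)|_{(0,T)\times\omega},
$$
*is injective for almost every $\beta$.*

*Proof.* *Step 1: Fredholm property.* Let $O_0$ be the same operator for (4.1) without the potential. Applying (N2) to $\dot p$, we see that $O_0$ is bounded below if $T\ge T_0$. By the compactness of multiplication operators, $O(\beta)-O_0$ is compact.

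Consequently, $O(\beta)$ has a finite-dimensional kernel and is bounded below whenever it is injective. Injectivity is then stable under small perturbations of the potential in $L^1L^3$. The same statements hold for any potential in $C([0,T];L^3)$.

*Step 2: One good path.* First replace $f'(u)$ by $q=f'(\hat u)\in L^\infty(D)$, where $(\hat u,0)$ is an equilibrium, and take the time interval $[0,T_0+1]$. We use the classical argument of [BLR].

Let $\mathcal K$ be the kernel, and let $L$ be the generator of (4.1). If $z\in\mathcal K$, the difference quotients $(e^{sL}z-z)/s$, $0<s<1$, belong to the finite-dimensional kernel for the interval $[0,T_0]$. They converge in $\mathcal H_-$, and hence in $\mathcal H$. Thus $Lz\in\mathcal K$.

If $\mathcal K\ne0$, its complexification contains an eigenvector of $L$. This gives a non-zero solution of
$$
-\Delta\phi+(\nu^2-\nu a+q)\phi=0,\qquad\nu\in\mathbb C,
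$$
that vanishes on $\omega$, which contradicts elliptic unique continuation. Hence $\mathcal K=0$.

The set of equilibria is compact. By Step 1, there is $\delta>0$ such that injectivity on $[s,s+T_0+1]$ holds along any unforced trajectory that is $\delta$-close to an equilibrium at time $s$. By (3.5) and Lemma 3.3, the unforced trajectory issued from $y\in B_R$ has this property for some $s\le C\ln(2+R)$. Thus $O(0)$ is injective if $C_*$ is large.

*Step 3: Analyticity.* The set $\mathcal G$ of paths for which $O(\beta)$ is injective is open and non-empty. Let $\{g_k\}\subset\mathsf H_T$ be dense in $\Omega_T$. The complement of $\mathcal G$ is the union of the sets
$$
\mathcal Z_k=\{\beta\notin\mathcal G:\ \beta+g_k\in\mathcal G\}.
$$
The function $s\mapsto O(\beta+sg_k)^*O(\beta+sg_k)$ is real-analytic, and its values are compact perturbations of the invertible operator $O_0^*O_0$. By the analytic Fredholm theorem, $\mathcal Z_k$ meets every line parallel to $g_k$ in a countable set. The conditional laws of the Wiener measure on these lines have no atoms, so $\mathcal Z_k$ is a null set. ∎

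This proves Proposition 4.1.

## 5. Irreducibility

**Proposition 5.1.** *For any $R>0$ there is $R_*>0$ with the following property. Let $\beta,\beta'$ be independent Brownian motions. For any $\delta>0$ and all sufficiently large $t$,*
$$
\inf_{y,y'\in B_R}\mathbb P\big\{|S_t(y,\beta)-S_t(y',\beta')|_-<\delta,\ \ |S_t(y,\beta)|\vee|S_t(y',\beta')|<R_*\big\}>0.
$$

### 5.1. Saturation

Let $\mathcal R_t(y)$ be the closure in $\mathcal H$ of $\{S_t(y,\beta):\beta\in\Omega_t\}$. The Wiener measure has full support, so $\mathcal R_t(y)$ is the support of $P_t(y,\cdot)$. The following lemma is an instance of the method of [AS, GHM].

**Lemma 5.2.** *Replace the noise in (1.1) by a force $g\in L^1(0,t;L^2(\omega))$. Then the solution issued from $y$ belongs to $\mathcal R_t(y)$ at time $t$.*

*Proof.* Let $\mathcal V$ be the set of $\psi\in L^2(D)$ such that, for all $y\in\mathcal H$ and $r\in\mathbb R$,
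$$
\operatorname{dist}\big(y+(0,r\psi),\mathcal R_s(y)\big)\to0\quad\text{as }s\to0.
$$
By concatenation and continuity of the flow, $\mathcal V$ is a closed subspace. It contains the profiles.

The conclusion of the lemma holds for any $g\in L^1(0,t;\mathcal V)$. Indeed, we may take $g$ continuous and replace its Duhamel integral by Riemann sums. This approximates the solution by one that receives finitely many velocity kicks from $\mathcal V$ at times less than $t$. Each kick can be realised approximately in an arbitrarily short time, which we take out of the next period of free evolution.

By (N1), it remains to show that $\mathcal A\subset\mathcal V$. By polarisation, it is enough to prove that $\psi^3\in\mathcal V$ whenever $\psi\in\mathcal V\cap\mathcal A$.

Take $\Theta\in C_c^\infty(0,1)$ with $\int\Theta^3=-r$. Put $\theta(\tau)=s^{-1/3}\Theta(\tau/s)$, and apply the force $g=\ddot\theta\psi$ on $[0,s]$. The pair
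$$
Y=(u-\theta\psi,\ v-\dot\theta\psi+a\theta\psi)
$$
coincides with $(u,v)$ at times $0$ and $s$, and it satisfies
$$
\dot Y=AY-(0,\theta^3\psi^3)+O_{\mathcal H}\big((1+\theta^2)(1+|Y|^3)\big).
$$
As $s\to0$, the integral $\int_0^s|\theta|^3$ stays bounded, while $\int_0^s(1+\theta^2)\to0$. Hence $Y(s)\to y+(0,r\psi^3)$. Since $Y(s)\in\mathcal R_s(y)$, we conclude that $\psi^3\in\mathcal V$. ∎

### 5.2. Controlled waves with a positive mean square

**Lemma 5.3.** *There are constants $T_1,c,C>0$ and a function $\sigma_*\in L^\infty(D)$, with $\sigma_*\ge c$, that have the following property. For any $t>2T_1$ there exist:*

- *a function $\sigma$ on $Q_t=(0,t)\times D$ such that $0\le\sigma\le C$, and $\sigma(s,\cdot)=\sigma_*$ for $T_1\le s\le t-T_1$;*
- *finite-energy solutions $w_N$ of $\ddot w_N+a\dot w_N-\Delta w_N=g_N$, with $g_N\in L^2((0,t)\times\omega)$, whose Cauchy data vanish at times $0$ and $t$,*

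*such that, as $N\to\infty$ along a subsequence,*
$$
w_N\rightharpoonup0\ \text{ in }L^6(Q_t),\qquad w_N^2\rightharpoonup\sigma\ \text{ in }L^3(Q_t),\qquad w_N^3\rightharpoonup0\ \text{ in }L^2(Q_t),\tag{5.1}
$$
$$
\int_0^te^{-\alpha(t-s)}\|w_N(s)\|_6^3\,ds\le C.\tag{5.2}
$$

*Proof.* *Step 1: Waves that appear and disappear.* By duality, (N2) provides a bounded linear operator $\mathcal H\to L^2((0,T_0)\times\omega)$ that assigns to each state a control steering the linear damped equation to zero in time $T_0$.

For $y\in\mathcal H$ and $s>0$, let $Y^s[y]$ be the trajectory that equals $e^{rA}y$ for $r\le s$, is steered to zero by this control on $[s,s+T_0]$, and vanishes afterwards. Take smooth probability densities $\rho_0$ and $\rho_1$ with compact supports in $(0,1)$ and $(T_0+2,T_0+3)$, respectively. Put $\rho=\rho_1-\rho_0$ and
$$
Y_\rho[y](r)=\int\rho(s)\,Y^s[y](r)\,ds.
$$
This is a trajectory of the linear equation with a control $g_\rho[y]$ supported in $\omega$. Since $\int\rho=0$, it vanishes for $r\le0$. It also vanishes for $r\ge T_1:=2T_0+3$. Moreover,
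$$
Y_\rho[y](r)=e^{rA}y\qquad\text{for }r\in I:=[T_0+1,T_0+2].\tag{5.3}
$$

Averaging in $s$ makes the control regular (for other constructions of regular controls, see [EZ]). Indeed, $Y^s[y](r)-e^{rA}y$ and the corresponding control depend only on $r-s$ and, linearly, on $e^{sA}y$. Changing the integration variable to $r-s$, we find that, for $y\in D(A)$,
$$
\partial_rY_\rho[y]=Y_\rho[Ay]+Y_{\rho'}[y],\qquad\partial_rg_\rho[y]=g_\rho[Ay]+g_{\rho'}[y].
$$
Thus $\partial_rY_\rho[y]$ in $\mathcal H$ and $g_\rho[y]$ in $L^2$ are bounded by $C|Ay|$, uniformly in $r$. Let $b[y]$ be the first component of $Y_\rho[y]$. Using the equation to estimate $\Delta b[y]$, we obtain
$$
\|b[y](r)\|_{H^1}\le C|y|,\qquad\|b[y](r)\|_{H^2}\le C|Ay|.\tag{5.4}
$$

*Step 2: The mean square.* Let $\mathcal H_N$ be the span of the vectors $(e_j,0)$ and $(0,e_j)$ with $\lambda_j\le N^2$. Let $\{y_i\}$ be an orthonormal basis of $\mathcal H_N$, and define
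$$
\varsigma_N(r,x)=\frac1N\sum_ib[y_i](r,x)^2.
$$
On $\mathcal H_N$ we have $|Ay|\le CN|y|$. By (5.4) and Agmon's inequality $\|b\|_\infty^2\le C\|b\|_{H^1}\|b\|_{H^2}$, the functional $y\mapsto b[y](r,x)$ has norm at most $C\sqrt N$ on $\mathcal H_N$. Therefore $0\le\varsigma_N\le C$. Along a subsequence, $\varsigma_N$ converges weakly-$*$ in $L^\infty$ to a function $\varsigma$.

We claim that $\varsigma\ge c$ almost everywhere on $I\times D$. Fix a cube $Q\subset D$. Let $\phi_k$ be its orthonormal Dirichlet eigenfunctions, extended by zero, and let $\mu_k$ be their eigenvalues. For $r\in I$, put $\ell_k(y)=(b[y](r),\phi_k)$.

By (5.3) and the invertibility of $e^{rA}$, the norm of $\ell_k$ on $\mathcal H$ is at least $c\|\phi_k\|_{H^{-1}}\ge c\mu_k^{-1/2}$. Its norm on $\mathcal H_-$ is at most $C$. Since $|y|_-\le N^{-1}|y|$ for $y\perp\mathcal H_N$, we get
$$
\sum_i\ell_k(y_i)^2\ge\frac{c^2}{\mu_k}-\frac{C^2}{N^2}\ge\frac1{N^2}\qquad\text{if }\mu_k\le\varepsilon^2N^2,
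$$
where $\varepsilon>0$ is independent of $Q$ and $r$. For large $N$, at least $c|Q|\varepsilon^3N^3$ indices $k$ satisfy this restriction. Bessel's inequality gives $\int_Q\varsigma_N(r,x)\,dx\ge c|Q|$, and the claim follows.

Now put
$$
\sigma_*(x)=\int_0^{T_1}\varsigma(r,x)\,dr,\qquad\sigma(s,x)=\int_0^{t-T_1}\varsigma(s-\tau,x)\,d\tau.
$$
These functions have the required properties.

*Step 3: Gaussian superposition.* With independent Brownian motions $B_i$, define
$$
w_N(s)=\frac1{\sqrt N}\sum_i\int_0^{t-T_1}b[y_i](s-\tau)\,dB_i(\tau).
$$
Almost surely, this is a finite-energy solution with a control in $L^2((0,t)\times\omega)$, and its Cauchy data vanish at times $0$ and $t$. It is a centred Gaussian field. Its variance $\int_0^{t-T_1}\varsigma_N(s-\tau,x)\,d\tau$ is bounded by $C$ and converges weakly-$*$ to $\sigma$.

For fixed $s$, let $\mathcal C_N(x,x')$ be its covariance. As an operator on $L^2(D)$, it has trace at most $C$. By the first bound in (5.4), its norm is at most $C/N$. Hence
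$$
\iint\mathcal C_N^2\,dx\,dx'\le C/N.
$$
By Wick's formula, for any bounded $\phi$ and $k=1,2,3$,
$$
\operatorname{Var}\int_D\phi\,w_N(s)^k\,dx\le C\|\phi\|_\infty^2\iint|\mathcal C_N|\,dx\,dx'\to0.
$$
Thus the convergences in (5.1) hold in probability when tested against any fixed bounded function.

We also have $\mathbb E\|w_N(s)\|_6^6\le C$. By Chebyshev's inequality, with probability at least $1/2$ the function $w_N$ satisfies (5.2) and lies in a fixed ball of $L^6(Q_t)$. Using a countable dense family of test functions, we can choose one realisation for each $N$ so that (5.1) and (5.2) hold. ∎

### 5.3. Proof of Proposition 5.1

*Step 1: The averaged equation.* Fix $M$ so large that $f'(u)+3M\sigma_*(x)\ge0$ for all $u$ and almost all $x$. On $[0,t]$, consider
$$
\ddot U+a\dot U-\Delta U+f(U)+\tfrac12M\sigma f''(U)=h,\qquad(U,\dot U)(0)=y\in B_R.\tag{5.5}
$$
On $[T_1,t-T_1]$, this is an autonomous equation of the type considered in Lemma 3.3. Its potential is convex. It therefore has a unique equilibrium $e_*$, and its energy exceeds the minimum by at least $\frac12|(U,\dot U)-e_*|^2$.

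On this interval the energy is non-increasing. On the two remaining intervals, which have length $T_1$, it is controlled by the Gronwall inequality. Hence the solutions of (5.5) are bounded by a constant $C(R)$ independent of $t$.

By Lemma 3.3 and the monotonicity of the energy, $(U,\dot U)(t-T_1)\to e_*$ as $t\to\infty$, uniformly in $y\in B_R$. The flow over the last interval is Lipschitz on bounded sets, uniformly in $t$. Thus, for large $t$, the values at time $t$ of any two solutions issued from $B_R$ are within $\mathcal H_-$-distance $\delta/4$ of each other.

*Step 2: Approximation.* Fix such a $t$. Let $u_N$ be the solution of (1.1) issued from $y$, with the noise replaced by $\sqrt M\,g_N$. The function $U_N=u_N-\sqrt M\,w_N$ has the same Cauchy data as $u_N$ at times $0$ and $t$. It satisfies
$$
\ddot U_N+a\dot U_N-\Delta U_N+f(U_N)+\sqrt Mf'(U_N)w_N+\tfrac12Mf''(U_N)w_N^2+M^{3/2}w_N^3=h.\tag{5.6}
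$$

Let $t_N\le t$ be the largest time such that $\int_0^{t_N}\|U_N-U\|_6^3\,ds\le1$. On $[0,t_N]$, the nonlinear terms in (5.6) are bounded in $L^1L^2$, uniformly in $N$. So $U_N$ is bounded in the energy norm and, by (L2), in $L^5L^{10}$.

By (C) and (5.1), we can pass to the limit in (5.6) along subsequences. Every limit solves (5.5), and so equals $U$. Hence $\int_0^{t_N}\|U_N-U\|_6^3\,ds\to0$. It follows that $t_N=t$ for large $N$, and that
$$
(u_N,\dot u_N)(t)\rightharpoonup(U,\dot U)(t)\quad\text{in }\mathcal H.
$$
The Duhamel formula, (L1) and (5.2) also give
$$
|(u_N,\dot u_N)(t)|\le CR+C\int_0^te^{-\alpha(t-s)}\big(1+\|U_N\|_6^3+\|w_N\|_6^3\big)ds\le R_1,
$$
where $R_1$ depends only on $R$.

*Step 3: Uniformity.* By Steps 1 and 2 and Lemma 5.2, for any $y,y'\in B_R$ the event
$$
|S_t(y,\beta)-S_t(y',\beta')|_-<\delta/2,\qquad|S_t(y,\beta)|\vee|S_t(y',\beta')|<R_1+1\tag{5.7}
$$
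has positive probability. Put $R_*=R_1+2$, and increase $t$ if necessary so that $2R\|e^{tA}\|<1$.

Suppose that $y_k\rightharpoonup y$ and $y_k'\rightharpoonup y'$ in $B_R$. By Lemma 3.1, any pair $(\beta,\beta')$ satisfying (5.7) belongs, for large $k$, to the event in Proposition 5.1 for $(y_k,y_k')$. Fatou's lemma and the weak compactness of $B_R$ show that the infimum is positive. ∎

## 6. Proof of Theorem 2.1

### 6.1. Coupling of nearby solutions

Let $\varrho_T>0$ be the norm of $e^{TA}$ on $\mathcal H_-$. The next lemma uses the approximate inverses of [KNS] in a locally constant form.

**Lemma 6.1.** *Let $T\ge C_*\ln(2+R)$ and $\varepsilon>0$. There are $\delta,C_\varepsilon>0$ with the following property. For any $y,y'\in B_R$ with $|y-y'|_-\le\delta$, one can construct two Brownian motions $\beta,\beta'$ and a partition of the probability space into events $\mathsf A_1,\mathsf A_2,\mathsf A_3$ such that:*

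1. *on $\mathsf A_1$, we have $|S_T(y,\beta)-S_T(y',\beta')|_-\le2\varrho_T|y-y'|_-$;*
2. *on $\mathsf A_2$, we have $\beta'=\beta$, and $\mathbb P(\mathsf A_2)\le\varepsilon$;*
3. *$\mathbb P(\mathsf A_3)\le C_\varepsilon|y-y'|_-$.*

*Proof.* Since $B_R$ is compact for $|\cdot|_-$, it suffices to treat $y,y'$ in a $|\cdot|_-$-neighbourhood of a given $y_0\in B_R$.

Let $\beta_0$ be a path for which the conclusion of Proposition 4.1 holds with initial point $y_0$, and let $q_0=f'(u)$ be the corresponding potential. The operator $J_{q_0}-e^{TA}$ is compact, and $K_{q_0}$ has dense range. Hence there is a bounded finite-rank operator $L:\mathcal H_-\to\mathsf H_T$ such that
$$
\|J_{q_0}-e^{TA}+K_{q_0}L\|<\varrho_T.
$$
By (3.4) and Lemma 3.1,
$$
\big|S_T(y',\beta+L(y'-y))-S_T(y,\beta)\big|_-\le2\varrho_T|y'-y|_-\tag{6.1}
$$
for all $\beta$ near $\beta_0$ and all $y,y'\in B_R$ near $y_0$.

Choose a compact set of such paths $\beta_0$ with Wiener measure at least $1-\varepsilon$. We obtain finitely many operators $L_1,\dots,L_k$ and Lipschitz functions $\chi_i:\Omega_T\to[0,1]$ with the following properties. The sum $\sum_{i\ge1}\chi_i$ is at most $1$ and equals $1$ on the compact set. Inequality (6.1) holds with $L=L_i$ whenever $\chi_i(\beta)>0$ and $y,y'$ lie in a fixed neighbourhood of $y_0$.

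Put $\chi_0=1-\sum_{i\ge1}\chi_i$, $g_0=0$ and $g_i=L_i(y'-y)$. Given $\beta$, choose an index $\iota$ with conditional probabilities $\chi_i(\beta)$, and set $\tilde\beta=\beta+g_\iota$.

The law of $\tilde\beta$ has density $\sum_i\chi_i(\cdot-g_i)\,\mathfrak e_i$ with respect to the Wiener measure, where $\mathfrak e_i$ is the Cameron–Martin density of the shift by $g_i$. The $L^1$ distance from this density to $1$ is at most
$$
\sum_i\big(\operatorname{Lip}(\chi_i)\|g_i\|_{\Omega_T}+\|\mathfrak e_i-1\|_{L^1}\big)\le C_\varepsilon|y-y'|_-.
$$
By maximal coupling, there is a Brownian motion $\beta'$ with $\mathbb P\{\beta'\ne\tilde\beta\}\le C_\varepsilon|y-y'|_-$. Take $\mathsf A_3=\{\beta'\ne\tilde\beta\}$, $\mathsf A_2=\{\iota=0\}\setminus\mathsf A_3$, and let $\mathsf A_1$ be the remaining event. ∎

### 6.2. Verification of (2.2) and (2.3)

Let $X,X'$ be solutions issued from $y,y'$ and driven by the same noise. By (3.4) and the Gronwall inequality,
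$$
\sup_{t\le T}|X_t-X_t'|_-\le Ce^{\Lambda_T}|y-y'|_-,\qquad\Lambda_T=C_1\int_0^T\big(V(X_t)+V(X_t')\big)dt.\tag{6.2}
$$
Put $\eta=\eta_0/2$ and $\mathcal E=e^{\eta V}$. Fix $\theta\in(0,1]$ such that $8\theta C_1\le c\eta$, where $c$ is the constant in (3.6). Following [BKS], define
$$
d(y,y')=1\wedge\Big[K|y-y'|_-^\theta\big(\mathcal E(y)+\mathcal E(y')\big)\Big],
$$
where $K\ge1$ will be chosen below.

Suppose that $d(y,y')<1$. By symmetry, we may assume that $V(y')\le V(y)$. For large $T$, (3.6) gives
$$
\mathbb E\big[\mathcal E(X_T)^2+\mathcal E(X_T')^2\big]\le C\mathcal E(y),\qquad\mathbb Ee^{4\theta\Lambda_T}\le e^{CT}\mathcal E(y),\tag{6.3}
$$
with $C$ independent of $T$. By Hölder's inequality, for any event $\mathsf A$,
$$
\mathbb E\big[\mathbf 1_{\mathsf A}\,d(X_T,X_T')\big]\le e^{C_2T}\,\mathbb P(\mathsf A)^{1/4}\,\mathcal E(y)^{-1/4}\,d(y,y').\tag{6.4}
$$

If $\eta V(y)\ge4(C_2T+1)$, we take $\mathsf A$ to be the whole space and obtain
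$$
W_d\big(P_T(y,\cdot),P_T(y',\cdot)\big)\le\tfrac12d(y,y').\tag{6.5}
$$

Otherwise, $y,y'\in B_R$ with $R=C_3\sqrt T$. We use the coupling of Lemma 6.1 and choose the parameters in the following order.

1. By the first inequality in (6.3), the contribution of $\mathsf A_1$ to the mean of $d$ is at most $C(2\varrho_T)^\theta d(y,y')$. By (L1), we can fix $T$ so large that $C(2\varrho_T)^\theta\le1/6$ and $T\ge C_*\ln(2+C_3\sqrt T)$.
2. Fix $\varepsilon$ such that $e^{C_2T}\varepsilon^{1/4}\le1/6$. By (6.4), the contribution of $\mathsf A_2$ is at most $d(y,y')/6$.
3. Fix $K\ge6C_\varepsilon$ such that $K^{-1/\theta}\le\delta$. Then the lemma applies to $y,y'$, and the contribution of $\mathsf A_3$ is at most $C_\varepsilon|y-y'|_-\le d(y,y')/6$.

Thus (6.5) holds whenever $d(y,y')<1$. Since $d\le1$, the operator $P_T^*$ does not increase $W_d$. Hence (2.2) holds with $t_*=nT$ for every $n\ge1$.

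Now apply Proposition 5.1 to a ball containing $\{V\le4K_V\}$. Choose $\delta$ so small that $d\le1/2$ for pairs of points of $B_{R_*}$ at $\mathcal H_-$-distance less than $\delta$. This gives (2.3) with $t_*=nT$ for all large $n$.

Theorem 2.3 now provides $\bar t$ and $\kappa_0>0$ such that
$$
W_{\tilde d}\big(P_t(y,\cdot),P_t(y',\cdot)\big)\le Ce^{-\kappa_0t}\,\mathcal E_{y,y'},\qquad t\in\bar t\,\mathbb N,\tag{6.6}
$$
where $\mathcal E_{y,y'}=\mathcal E(y)+\mathcal E(y')$.

### 6.3. Convergence in the energy space

Let $\epsilon\in(0,1/2)$ be small and $t$ large. Write $t=t_1+s$, with $t_1\in\bar t\,\mathbb N$ and $\epsilon t\le s\le\epsilon t+\bar t$. Couple the solutions at time $t_1$ according to (6.6), and drive them by the same noise afterwards. Since $\tilde d\ge1\wedge|y-y'|_-^{1/2}$,
$$
\mathbb P\big\{|X_{t_1}-X_{t_1}'|_->e^{-\kappa_0t/2}\big\}\le Ce^{-\kappa_0t/4}\mathcal E_{y,y'}.
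$$
Let $\Lambda$ be the quantity in (6.2) for the interval $[t_1,t]$. By (3.6),
$$
\mathbb P\{\Lambda>\kappa_0t/4\}\le Ce^{Cs-\theta\kappa_0t}\mathcal E_{y,y'},
$$
which decays exponentially in $t$ if $\epsilon$ is small.

Outside these two events, $\|u-u'\|\le Ce^{-\kappa_0t/4}$ on $[t_1,t]$. The Duhamel formula in $\mathcal H$ and (3.2) then give
$$
\begin{aligned}
|X_t-X_t'|\le{}&Ce^{-\alpha s}\big(|X_{t_1}|+|X_{t_1}'|\big)\\
&+Ce^{-\kappa_0t/24}\int_{t_1}^t\big(1+|X_\tau|^2+|X'_\tau|^2\big)\big(\|u\|_{10}+\|u'\|_{10}\big)^{5/6}d\tau.
\end{aligned}
$$
By (3.1) and (3.6), the integral has expectation at most $C(1+s)\mathcal E_{y,y'}$. We have thus found $\kappa>0$ such that
$$
|P_t(y,\cdot)-P_t(y',\cdot)|_L^*\le Ce^{-\kappa t}\mathcal E_{y,y'},\qquad t\ge0.\tag{6.7}
$$

Integrate (6.7) in $y'$ against $P_s(y,\cdot)$ and use (3.6). This shows that $P_t(y,\cdot)$ is a Cauchy family. By (6.7), its limit $\mu$ does not depend on $y$, and
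$$
|P_t(y,\cdot)-\mu|_L^*\le Ce^{-\kappa t}\mathcal E(y).
$$
The measure $\mu$ is stationary by the Feller property. It is the only stationary measure, because $P_t^*\nu\to\mu$ for every probability measure $\nu$ by dominated convergence.

Finally, at time $s_y=c^{-1}\ln V(y)$, inequality (3.6) gives $\mathbb E\mathcal E(X_{s_y})\le C$. By the Markov property,
$$
|P_t(y,\cdot)-\mu|_L^*\le Ce^{-\kappa(t-s_y)}=CV(y)^{\kappa/c}e^{-\kappa t}.
$$
For $t\le s_y$ this bound is trivial. We may assume that $\kappa\le c/4$, and then (2.1) follows from $V(y)\le C(1+|y|^4)$. ∎

## 7. Appendix

### Proof of Lemma 2.2

*Step 1: A criterion.* Let $\Phi=(\varphi_1,\dots,\varphi_m)$ and $\omega=\{x\in D:\Phi(x)\ne0\}$. Suppose that $\Phi(x)=\pm\Phi(x')\ne0$ implies $x=x'$.

The non-empty products of an even number of profiles then span a subalgebra of $C_0(\omega)$ that separates points and vanishes nowhere. It is dense by the Stone–Weierstrass theorem. If $g\in L^2(\omega)$ is orthogonal to $\mathcal A$, then each $g\varphi_j$ annihilates this subalgebra, and so $g=0$. Thus (N1) holds.

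For the profiles (1.2), the ratios $\varphi_{i+1}/\varphi_1$ are the coordinates $x_i$. This proves (a).

*Step 2: Eigenfunctions.* By Hopf's lemma, $\partial_ne_1\neq0$ on $\partial D$. Hence $\psi\mapsto\psi/e_1$ is a continuous map from the smooth functions vanishing on $\partial D$ into $C^\infty(\bar D)$.

Let $\mathcal D$ be the space of smooth $\psi$ such that $\Delta^k\psi=0$ on $\partial D$ for all $k\ge0$. Eigenfunction expansions of elements of $\mathcal D$ converge in $C^\infty(\bar D)$. The space $\mathcal D$ contains $C_c^\infty(D)$. It also contains functions with any prescribed smooth normal derivative: one solves the Cauchy problem for $\Delta\psi=0$ as a formal power series at $\partial D$ and applies Borel's lemma.

Consequently, $e_1$ and the ratios $\psi/e_1$, $\psi\in\mathcal D$, separate the points and the tangent vectors of $\bar D$. The same is then true of $e_1$ and the ratios $e_j/e_1$. By compactness, the map
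$$
(e_1,\ e_2/e_1,\ \dots,\ e_N/e_1)
$$
is injective on $\bar D$ for some $N=N(D)$. Since $e_1>0$ in $D$, Step 1 gives (b). ∎
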